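\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\dbar{\overline\partial}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cB{\mathcal B}
\def\cC{\mathcal C}
\def\fc{\mathfrak c}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{sublem}[thm]{Sublemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conds}[thm]{Condition}
\numberwithin{equation}{section}

\begin{document}

\title[The Atiyah-Floer conjecture over the integers]
{Holomorphic strips, instantons with Lagrangian boundary conditions, and the Atiyah-Floer conjecture over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Atiyah-Floer conjecture with integer coefficients. Take a Heegaard splitting of genus at least $3$ of an integral homology sphere, or of a $3$-manifold with an admissible $SO(3)$ bundle. Holomorphic strips in the smooth part of the $SU(2)$ character variety of the Heegaard surface define a $\Z/8$-graded chain complex over $\Z$. We show that it is isomorphic to Floer's instanton complex.
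\par
No adiabatic limit or virtual fundamental chain is used. Donaldson's solution of the Dirichlet problem identifies strips with instantons exactly, and transversality is obtained by moving one Lagrangian.
\end{abstract}

\keywords{Atiyah-Floer conjecture, Lagrangian Floer homology, instanton, singular symplectic quotient}
\maketitle
\tableofcontents

\section{Introduction}

Let $Y$ be an integral homology $3$-sphere with a Heegaard splitting $H_0\cup_\Sigma H_1$. Let $R$ be the space of gauge equivalence classes of flat $SU(2)$ connections on $\Sigma$. A complex structure on $\Sigma$ makes the irreducible part $R^*\subset R$ a K\"ahler manifold. The connections which extend flatly over $H_i$ form a Lagrangian subspace $R(H_i)$. The Atiyah-Floer conjecture \cite{At} asserts that the instanton homology $I_*(Y)$ of \cite{Fl} is the Lagrangian Floer homology of $R(H_0)$ and $R(H_1)$.

Since $R$ is singular and $R^*$ is not compact, defining this Lagrangian Floer homology is part of the problem. Manolescu and Woodward \cite{MW} replaced $R$ by a Hamiltonian $SO(3)$-manifold whose reduction is $R$. Fukaya \cite{Fu1} constructed Kuranishi charts equivariant under a compact Lie group, and named the symplectic side of the conjecture as one of his goals. The resulting equivariant formulation is outlined in \cite{DF}. Analogues of the conjecture in which the moduli space of the surface is smooth were proved by Dostoglou and Salamon \cite{DS} for mapping tori, and by Daemi, Fukaya and Lipyanskiy \cite{DFL} for splittings along a disconnected surface with nontrivial bundle. See \cite{Wu} for cobordism maps in the framed case. An approach to the original conjecture was announced in \cite{LeL}; the later papers \cite{DF,DFL} treat that conjecture as open.

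Our main result is the conjecture in its original setting.

\begin{thm}\label{thm11}
Suppose that $\Sigma$ has genus $g\ge3$, and fix a complex structure on it. Let $L_0=R(H_0)$, and let $L_1$ be a generic small Hamiltonian perturbation of $R(H_1)$ with compact support in $R^*$.
\begin{enumerate}
\item Up to translation there are finitely many holomorphic strips of index $1$ in $R^*$ which have boundary on $L_0,L_1$ and join two points of $L_0\cap L_1\cap R^*$. All of them are regular.
\item Their signed count is the differential of a relatively $\Z/8$-graded chain complex $CF_*(L_0,L_1)$ over $\Z$.
\item This complex is isomorphic to an instanton Floer chain complex of $Y$. In particular
$$
HF_*(L_0,L_1;\Z)\cong I_*(Y;\Z).
$$
\end{enumerate}
The same holds for every closed oriented $3$-manifold with an admissible $SO(3)$ bundle.
\end{thm}

Theorem \ref{main} is the detailed version. It follows that $HF_*(L_0,L_1;\Z)$ does not depend on the splitting, the complex structure or the perturbation.

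\begin{rem}
Any splitting can be stabilized so that $g\ge3$. The bound is what keeps strips of index $1$ away from the singular locus. We do not compare $HF_*$ with the equivariant model of \cite{DF}.
\end{rem}

We follow the division of the problem proposed by Salamon \cite{Sa}. Between the two theories he placed a third, which counts instantons on $\R\times[0,1]\times\Sigma$ with Lagrangian boundary conditions. Its analysis was developed by Wehrheim, Salamon and Mrowka \cite{W1,W2,SW,MrW}. The plan was to compare it with holomorphic strips by shrinking $\Sigma$, and the reducible connections make that limit hard to control. We show that no limit is needed.

\begin{thm}\label{thm12}
For any K\"ahler metric on $\Sigma$, holomorphic strips in $R^*$ correspond bijectively to those instantons on $\R\times[0,1]\times\Sigma$ with Lagrangian boundary conditions and irreducible limits whose restriction to every copy of $\Sigma$ is stable. The correspondence preserves index and regularity, and identifies the determinant lines.
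\end{thm}

See Theorem \ref{corr}. The main tool is Donaldson's theorem \cite{D1} on the Dirichlet problem for Hermitian Yang-Mills metrics. The principle that this problem converts holomorphic data on a bordered domain into solutions of a gauge theoretic equation is his. A version for vortices is in \cite{Ve}.

Theorem \ref{thm12} depends on the action of the complex gauge group, which holonomy perturbations on $[0,1]\times\Sigma$ do not respect. So we must obtain transversality by moving $L_1$ alone, as in \cite{Oh}. The difficulty is that the boundary of a strip may run several times over the same arc, and the contributions of the different passages may cancel. We look near a corner of the strip, an idea which appears in \cite{EES}. For generic $L_1$ the passage through the corner contributes an irrational power of the distance to the corner, and all other passages contribute rational powers. Hence they cannot cancel.

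It then remains to replace the boundary conditions by the handlebodies. We use a $4$-manifold with four ends. Its instantons define a chain map which is triangular with respect to the Chern-Simons functional. The shape of the domain and the triangularity argument are taken from \cite{LL,Fu2,DFL}. The additional work in our case concerns the reducible connections on the handlebodies.

Section \ref{sec:review} collects the results we quote. Theorem \ref{thm12} is proved in Section \ref{sec:corr}. The main theorem is stated in Section \ref{sec:statement}, and Section \ref{sec:proof} reduces it to two propositions. These are proved in Sections \ref{sec:trans} and \ref{sec:chain}.

\section{Instantons with Lagrangian boundary conditions: Review}\label{sec:review}

\subsection{The Lagrangians}\label{subsec:lag}

\begin{defn}
Let $P$ be an $SO(3)$ bundle on a closed connected oriented $3$-manifold $Y$. The pair $(Y,P)$ is \emph{admissible} if $Y$ is an integral homology sphere, or if $w_2(P)$ is nonzero on some closed oriented surface in $Y$.
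\end{defn}

Gauge transformations are sections of $P\times_{\rm Ad}SU(2)$. Floer's group $I_*(Y,P)$ is then relatively $\Z/8$-graded \cite{Fl,D2}. We fix an admissible pair, a splitting
$$
Y=H_0\cup([0,1]\times\Sigma)\cup H_1
$$
of genus $g\ge3$, and a K\"ahler metric on $\Sigma$. The middle piece has the product metric and orientation. Over $\Sigma$ and over each $H_i$ the bundle $P$ is trivial, so there we regard connections as $SU(2)$ connections. We write $\langle\xi,\eta\rangle=-\tr(\xi\eta)$.

By \cite{NS}, $R^*$ is the moduli space of stable bundles of rank $2$ with trivial determinant. Its complex dimension is $n=3g-3$, and we denote its K\"ahler form by $\omega$. In a holomorphic family of bundles the non-stable members form a closed analytic subset.

Restriction embeds $R(H_i)=SU(2)^g/\text{conjugation}$ in $R$. The reducible points of $SU(2)^g$ form two strata: the noncentral ones have codimension $2g-2$, and the central ones have codimension $3g$. If $Y$ is a homology sphere, the only reducible point of $R(H_0)\cap R(H_1)$ is the trivial connection $\theta$, and it is nondegenerate. In the other admissible case there is no reducible intersection point, and all references to $\theta$ should be ignored.

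Choose a compact set $Q\subset R(H_1)\cap R^*$ whose interior contains all the irreducible intersection points, and a Weinstein neighborhood of $R(H_1)$ near $Q$. Let $\mathfrak F$ be a separable Banach space of smooth functions supported in $Q$, of Floer's $C^\varepsilon$ type. We choose it so that, for each open $U\subset Q$, its elements supported in $U$ are dense in $C_c^\infty(U)$. For small $f\in\mathfrak F$ we obtain $L_1=L_1^f$ from $R(H_1)$ by replacing $Q$ with the graph of $df$. We put
$$
L_0=R(H_0),\qquad L_i^*=L_i\cap R^*,\qquad \fc=L_0^*\cap L_1^*,\qquad \fc^+=\fc\cup\{\theta\}.
$$
Let $\cL_i$ be the set of flat connections on $\Sigma$ whose class lies in $L_i$. It is a gauge invariant Lagrangian submanifold of the space of $L^p$ connections, $p>2$. Near the reducibles this is the case of a handlebody \cite[Section 2]{SW}, and elsewhere $\cL_i$ is the preimage of a submanifold of $R^*$. Its quotient by the based gauge group is diffeomorphic to $SU(2)^g$.

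\subsection{Analytic results}\label{subsec:analysis}

A \emph{holonomy perturbation} on a $3$-manifold is a smooth function of finitely many averaged traces of holonomies along thickened loops in the interior \cite{Ta}, or a convergent sum of such functions.

We consider oriented Riemannian $4$-manifolds $W$ with finitely many ends $[0,\infty)\times M$, where $M$ is compact and may have boundary. Each component of $\partial W$ has a product neighborhood $\R\times[0,\epsilon)\times\Sigma$ and is labelled by $\cL_0$ or $\cL_1$. A copy $\{z\}\times\Sigma$ of $\Sigma$ is called a \emph{slice}. The equation is
\begin{equation}\label{asd}
(F_A+*_3\nabla h(A))^+=0,\qquad A|_{\{z\}\times\Sigma}\in\cL_i\ \text{ on the boundary slices}.
\end{equation}
Here the perturbation $h$ acts on the cross sections of a cylinder in the interior of $W$. Let $D_A$ be the linearization together with $d_A^*$. Its boundary conditions are $*a|_{\partial W}=0$ and $a|_{\{z\}\times\Sigma}\in T\cL_i$. We fix $p>4$ and quote the following.

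\begin{enumerate}
\item[(A1)] Solutions of class $W^{1,p}$ are gauge equivalent to smooth ones. The operator $D_A$ and its adjoint satisfy elliptic estimates and elliptic regularity near each boundary slice. See \cite{W1} and \cite[Section 4]{SW}.
\item[(A2)] A sequence of solutions of bounded energy has a subsequence which converges modulo gauge in $W^{1,p}_{loc}$, away from finitely many interior points and boundary slices. The limit extends to a solution on $W$. Positive energy is lost at each exceptional point or slice. See \cite{W2} and \cite[Section 7]{SW} for the Lagrangians of handlebodies, and \cite{MrW} for gauge invariant Lagrangians with compact quotient by the based gauge group.
\item[(A3)] At a critical point on $M$, the Hessian $\mathcal H$ extended by gauge fixing is self-adjoint with compact resolvent. The operator $\partial_s+\mathcal H$ on $\R\times M$ is invertible for each exponential weight outside the spectrum of $\mathcal H$. See \cite[Sections 3 and 6]{SW}.
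\item[(A4)] Near a nondegenerate critical point, solutions of small energy on an end or a long neck decay exponentially. Regular solutions can be glued along an irreducible nondegenerate critical point, and gluing gives all nearby solutions. Under linear gluing there, indices add and determinant lines multiply. Gluing along $\theta$ adds $3$ to the sum of the indices. See \cite[Sections 5--7, 9, 10]{SW} and \cite{D2}.
\end{enumerate}

In \cite{SW} these results are written for $W=\R\times M$. Each concerns a neighborhood of a point or slice, or a single end or neck, and we apply them in that form. By (A1) and (A3), $D_A$ is Fredholm for small nonzero weights: one patches parametrices with cutoff functions which are constant on the slices near $\partial W$. Two of our ends will have degenerate critical sets. They are treated in Section \ref{sec:chain}.

Let $S=\R\times[0,1]$, with coordinate $z=s+it$. For $\alpha,\beta\in\fc^+$, let $\cB_S(\alpha,\beta)$ be the space of gauge equivalence classes of smooth connections on $S\times\Sigma$ which satisfy the boundary condition $\cL_i$ at $t=i$ and converge exponentially to $\alpha$ and $\beta$ as $s\to-\infty$ and $s\to+\infty$. Let $\cM_S(\alpha,\beta)$ be the subset where $F_A^+=0$. \emph{We never perturb the equation on $S\times\Sigma$.}

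\section{Holomorphic strips and instantons}\label{sec:corr}

In this section $L_0^*$ and $L_1^*$ are transversal and $\alpha,\beta\in\fc$. Let $\mathcal P(\alpha,\beta)$ be the space of smooth maps $u:S\to R^*$ which satisfy $u(s,i)\in L_i^*$ and converge exponentially to $\alpha$ and $\beta$. Let $\mathcal N(\alpha,\beta)$ be the subset of holomorphic maps, and $D_u$ the linearized Cauchy-Riemann operator.

A connection $A$ on $S\times\Sigma$ defines a holomorphic bundle $E_z$ on each slice. Where $E_z$ is stable we put $u_A(z)=[E_z]\in R^*$. The superscript ``st'' indicates the subset of connections for which every $E_z$ is stable. On the K\"ahler surface $S\times\Sigma$ the equation $F_A^+=0$ reads
\begin{equation}\label{hym}
F_A^{0,2}=0,\qquad \Lambda F_A=0 .
\end{equation}
The first equation makes $u_A$ holomorphic.

\begin{thm}\label{corr}
\begin{enumerate}
\item The map $A\mapsto u_A$ is a bijection $\cM_S^{\rm st}(\alpha,\beta)\to\mathcal N(\alpha,\beta)$.
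\item For $A\in\cM_S^{\rm st}(\alpha,\beta)$, the kernels and the cokernels of $D_A$ and $D_{u_A}$ are naturally isomorphic.
\item On all of $\cB_S^{\rm st}(\alpha,\beta)$ we have $\ind D_A=\ind D_{u_A}$. There is a continuous isomorphism $\det D_A\cong\det D_{u_A}$ which extends the one given by (2) and whose action on orientations is compatible with gluing.
\item The map $\cB_S^{\rm st}(\alpha,\beta)\to\mathcal P(\alpha,\beta)$ has a continuous section and connected fibers.
\end{enumerate}
\end{thm}

\subsection{Uniqueness of the instanton}

Suppose $u_A=u_{A'}$. The isomorphisms $E_z\to E'_z$ of determinant one form a double cover of $S$, and this cover is trivial. So there is a smooth complex gauge transformation $\gamma$ which is holomorphic on every slice. By the uniqueness of the flat metric on a stable bundle, $\gamma$ is unitary on the boundary slices, and $\gamma^*\gamma\to1$ as $|s|\to\infty$.

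We first prove (4). The path $(\gamma^*\gamma)^{\tau/2}$, $0\le\tau\le1$, together with a linear homotopy of the components along $S$, joins $A$ to $A'$ within the fiber. To define a section, represent $u(z)$ by a smooth family $A(z)$ of flat connections. Choose the components $A_s,A_t$ so that $\partial_sA-d_AA_s$ and $\partial_tA-d_AA_t$ are harmonic on each slice. They are unique because $A(z)$ is irreducible. The resulting connection $A_u$ is well defined up to gauge.

Now let $A$ and $A'$ solve (\ref{hym}). The $d\bar z$ components of $\dbar_A$ and $\gamma^{-1}\dbar_{A'}\gamma$ differ by a trace free endomorphism. It is holomorphic on each slice, since both operators are integrable, and so it vanishes by stability. Thus $\gamma$ is a holomorphic section of a bundle with $\Lambda F=0$, and $\tr(\gamma^*\gamma)$ is subharmonic. This function is at least $2$, with equality on the boundary and at infinity. Hence it is identically $2$ and $\gamma$ is unitary. This proves the injectivity in (1).

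\subsection{Existence of the instanton}

We use the following theorem \cite[Theorem 1]{D1}. \emph{Let $E$ be a holomorphic bundle on a compact connected K\"ahler manifold with nonempty smooth boundary. Every Hermitian metric on $E$ over the boundary extends uniquely to a smooth metric with $\Lambda F=0$.}

Let $u\in\mathcal N(\alpha,\beta)$. Since $u$ is holomorphic, $F^{0,2}_{A_u}=0$. The function $\Lambda F_{A_u}$ and its derivatives are $O(e^{-\delta|s|})$ for some $0<\delta<1$. Take smooth compact domains $S_m$ with
$$
[-m,m]\times[0,1]\subset S_m\subset[-m-1,m+1]\times[0,1].
$$
Let $k_m$ be Donaldson's solution on $S_m\times\Sigma$ whose boundary value is the original metric. We regard it as a positive endomorphism. Uniqueness for the determinant line gives $\det k_m=1$.

With $\Delta=\partial_s^2+\partial_t^2+\cdots$, we have $\Delta\log\tr k_m\ge-C|\Lambda F_{A_u}|$ by \cite[Lemma 3.1]{Si}. The positive functions $b_\pm=e^{\pm\delta s}\cos(t-\frac12)$ satisfy $\Delta b_\pm=-(1-\delta^2)b_\pm$. Comparing with large multiples of $b_+$ and $b_-$, we get
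\begin{equation}\label{czero}
0\le\log(\tfrac12\tr k_m)\le Ce^{-\delta|s|}
\end{equation}
with $C$ independent of $m$. For $m'>m$ the function $\tr(k_m^{-1}k_{m'})-2$ is nonnegative and subharmonic on $S_m\times\Sigma$. By (\ref{czero}) it is $O(e^{-\delta m})$ on the boundary. So the $k_m$ converge uniformly to some $k$, with $k=1$ on $\partial S\times\Sigma$ and $|k-1|\le Ce^{-\delta|s|/2}$.

Relative to a smooth reference metric, the equation for a metric $1+w$ is a Laplace equation for $w$ with a nonlinearity quadratic in $\nabla w$. If $w$ vanishes on the boundary and $\|w\|_\infty$ is small, the inequality $\|\nabla w\|_{2p}^2\le C\|w\|_\infty\|w\|_{W^{2,p}}$ absorbs the quadratic term. This gives local estimates of all derivatives up to the boundary. On a compact set we take as reference a fixed $k_m$ with $m$ large, and see that $k$ is a smooth solution. On the ends we take the original metric, and see that all derivatives of $k-1$ decay exponentially.

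Let $A$ be the transform of $A_u$ by $k^{1/2}$. It solves (\ref{hym}), has limits $\alpha,\beta$, and satisfies $u_A=u$. On a boundary slice $k=1$, so $A$ agrees there with $A_u$ and lies in $\cL_i$. This proves (1).

\subsection{The linearized operators}

Let $A\in\cB_S^{\rm st}(\alpha,\beta)$. Let $V$ be the space of smooth, exponentially decaying $1$-forms $a$ whose boundary slices are tangent to $\cL_i$. By Hodge theory on the slices we can write uniquely
\begin{equation}\label{decomp}
a^{0,1}=\dbar_A(\zeta_1+i\zeta_2)+\psi\,d\bar z+\xi .
\end{equation}
Here $\zeta_1,\zeta_2$ take values in $\mathfrak{su}(2)$, $\psi$ takes values in $\mathfrak{sl}(2,\C)$, and $\xi(z)$ is a harmonic $(0,1)$-form on the slice. So $\xi$ is a section of $u_A^*TR^*$. On the boundary, $T\cL_i$ is the direct sum of $TL_i^*$ and the exact forms. Therefore the boundary condition is equivalent to $\zeta_2=0$ and $\xi\in TL_i^*$ along $\partial S$. We put
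$$
D'a=\bigl(\Lambda d_Aa-[\Lambda F_A,\zeta_1],\ \ \dbar_Aa^{0,1}-[F_A^{0,2},\zeta_1+i\zeta_2]\bigr).
$$
The operator $D'\oplus d_A^*$ differs from $D_A$ by terms of order zero with decaying coefficients. These terms are compact, and they vanish if $A$ is an instanton.

The operator $D'$ kills $d_A\zeta_1$. The Neumann Laplacian is invertible because the limits are irreducible. Hence, by (A1), the kernel and cokernel of $D'\oplus d_A^*$ are those of $D'$ on $V/d_A\Omega^0$, which is the space of triples $(\zeta_2,\psi,\xi)$. Split the $(0,2)$-forms into their slicewise exact and harmonic parts. By the K\"ahler identities, $D'$ has the following form, up to nonzero constants:
\begin{equation}\label{triang}
\begin{pmatrix} d_A^*d_A&*&*\\ 0&\dbar_\Sigma&*\\ 0&0&D_{u_A}\end{pmatrix}.
\end{equation}
The first diagonal entry has Dirichlet boundary conditions and is invertible. The second is an isomorphism onto the slicewise exact forms, by stability. The third is a Cauchy-Riemann operator on $u_A^*TR^*$, and is the linearization at $u_A$ when $F_A^{0,2}=0$. This proves (2) and the equality of indices.

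Add to the domain of $D_{u_A}$ a finite dimensional space, mapped to compactly supported sections, so that it becomes surjective. By (\ref{triang}) the same space makes $D'$ surjective, and $a\mapsto\xi$ identifies the two enlarged kernels. This defines the isomorphism of determinant lines. The projection $a\mapsto\xi$ is continuous in $A$ and acts slice by slice. So it commutes with the cutoff functions of $s$ used in linear gluing. This proves (3), and Theorem \ref{corr} follows. \qed

\section{Definition of the Floer complex and the statement of the main theorem}\label{sec:statement}

\begin{defn}
A \emph{coherent orientation} is a choice of orientations of the line bundles $\det D_u$ over all $\mathcal P(\alpha,\beta)$, $\alpha,\beta\in\fc$, which is compatible with gluing. Given one, we put
$$
CF_*(L_0,L_1)=\bigoplus_{\alpha\in\fc}\Z\alpha,\qquad
\partial\alpha=\sum_{\beta\in\fc}\#\bigl(\mathcal N^1(\alpha,\beta)/\R\bigr)\,\beta .
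$$
Here the superscript indicates the part of index $1$. A strip has sign $+1$ if $\partial_su$ is a positive basis of $\ker D_u$, and $-1$ otherwise.
\end{defn}

\begin{thm}\label{main}
Let $(Y,P)$ be admissible and $g\ge3$. For $f$ in a residual subset of a neighborhood of $0$ in $\mathfrak F$, the following hold.
\begin{enumerate}
\item $L_0^*$ and $L_1^*$ are transversal. Each $\mathcal N^1(\alpha,\beta)/\R$ is a finite set of regular strips.
\item Coherent orientations exist. The index defines a relative $\Z/8$-grading of $\fc$, and $\partial\circ\partial=0$.
\item For a suitable coherent orientation, $CF_*(L_0,L_1)$ is isomorphic, as a graded chain complex over $\Z$, to the instanton complex of $(Y,P)$ defined by a small holonomy perturbation.
\item For every coherent orientation, $HF_*(L_0,L_1;\Z)\cong I_*(Y,P;\Z)$.
\end{enumerate}
\end{thm}

\section{Proof of the main theorem}\label{sec:proof}

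We deduce Theorem \ref{main} from the next two propositions.

\begin{prop}\label{trans}
For $f$ in a residual subset of a neighborhood of $0$ in $\mathfrak F$:
\begin{enumerate}
\item $L_0^*$ and $L_1^*$ are transversal.
\item If $\alpha\ne\beta$ are in $\fc^+$, every element of $\cM_S(\alpha,\beta)$ is regular.
\item If $\alpha\ne\beta$ are in $\fc$, every element of $\cM_S(\alpha,\beta)$ of index at most $2$ lies in $\cM_S^{\rm st}(\alpha,\beta)$.
\end{enumerate}
\end{prop}

\begin{prop}\label{chain}
Let $f$ be small and as in Proposition \ref{trans}. There is an instanton complex $(C_*(Y,P),\partial_Y)$ with set of generators $\fc$ and grading $\mu$, with the following properties.
\begin{enumerate}
\item For $\alpha,\beta\in\fc$, the index on $\cB_S(\alpha,\beta)$ is congruent to $\mu(\alpha)-\mu(\beta)$ modulo $8$. The determinant lines over these spaces have orientations compatible with gluing.
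\item Each $\cM_S^1(\alpha,\beta)/\R$ is finite. Let $\partial_S$ be the endomorphism of $\bigoplus_{\fc}\Z\alpha$ given by the signed counts.
\item There is an isomorphism $N:C_*(Y,P)\to\bigoplus_{\fc}\Z\alpha$ of degree $0$ with $N\partial_Y=\partial_SN$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{chain} (1), a solution of index $1$ has distinct limits. So Proposition \ref{trans} and Theorem \ref{corr} (1), (2) give
$$
\cM_S^1(\alpha,\beta)=\cM_S^{1,\rm st}(\alpha,\beta)\cong\mathcal N^1(\alpha,\beta),
$$
and all these solutions are regular. With Proposition \ref{chain} (2) this proves (1).

By Theorem \ref{corr} (3), (4), the grading and orientations of Proposition \ref{chain} (1) descend to $\mathcal P(\alpha,\beta)$. The bijection commutes with translation, so it preserves signs. Hence $\partial=\partial_S$, and Proposition \ref{chain} (3) gives (2) and (3) for this orientation.

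It remains to compare coherent orientations. Since $g\ge3$, we have $\pi_1(R^*)=0$ and $\pi_2(R^*)=\Z\oplus\Z/2$ \cite{DU}. The irreducible part of $SU(2)^g$ is $2$-connected, because its complement has codimension at least $4$. So $L_i^*$ is simply connected and $\pi_2(L_i^*)=\Z/2$. This group injects into $\pi_2(R^*)$, as one sees from $w_2$ of the $SO(3)$ bundle of irreducible representations. Therefore the space of paths from $L_0^*$ to $L_1^*$ is connected, with fundamental group $\Z$. The index $d$ of a generator is nonzero, since the anticanonical bundle of $R$ is ample \cite{DN}.

Two coherent orientations differ by a homomorphism from the fundamental groupoid of this path space to $\{\pm1\}$. After changing the signs of some generators, the two differentials therefore agree, except possibly for an overall sign in one degree modulo $d$. This affects neither $\partial\circ\partial=0$ nor the homology.
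\end{proof}

\section{Transversality and the angles at a corner}\label{sec:trans}

In this section we prove Proposition \ref{trans}. At a transversal point $\alpha\in\fc$ there is a unitary basis $e_1,\dots,e_n$ of $T_\alpha R^*$ such that
$$
T_\alpha L_0=\bigoplus_j\R e_j,\qquad T_\alpha L_1=\bigoplus_j\R e^{i\vartheta_j}e_j,\qquad 0<\vartheta_j<\pi .
$$

\begin{conds}\label{angles}
$L_0^*$ and $L_1^*$ are transversal. At each point of $\fc$ the numbers $\pi,\vartheta_1,\dots,\vartheta_n$ are linearly independent over $\mathbb Q$.
\end{conds}

Transversality is open and dense in $f$. By changing the Hessian of $f$ at an intersection point we can move $T_\alpha L_1$ freely. So each rational relation holds on a nowhere dense set, and Condition \ref{angles} is residual.

\subsection{Vanishing of the cokernel}

Let $A\in\cM_S(\alpha,\beta)$ with $\alpha\ne\beta$ in $\fc^+$. Let $\gamma(s)\in L_1$ be the class of $A$ on the slice over $(s,1)$. A variation of $f$ is a function $k$ on $L_1^*$, and it moves $L_1$ by the normal vector field $X_k$ which is $\omega$-dual to $dk$. Let $\widetilde V$ be the space of pairs $(a,k)$ such that:
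\begin{enumerate}
\item $a$ is of class $W^{1,p}$, with a small weight, and $k\in\mathfrak F$ vanishes near $\fc$.
\item On the slices over $t=0$, the form $a$ is tangent to $\cL_0$.
\item On the slices over $t=1$, it is congruent to $X_k(\gamma(s))$ modulo $T\cL_1$.
\end{enumerate}

\begin{lem}\label{coker}
Assume Condition \ref{angles}. Let $\nu$ be zero, or a continuous functional of the restriction of $a$ to one non-stable slice $\{z_0\}\times\Sigma$. If $z_0$ is an interior point, assume that $\nu$ vanishes on infinitesimal complex gauge transformations. Let $\eta$ be a continuous functional on the weighted $L^p$ space of self-dual forms such that
\begin{equation}\label{annih}
\eta(d_A^+a)=\nu(a)\qquad\text{for all }(a,k)\in\widetilde V .
\end{equation}
Then $\eta=0$.
\end{lem}

\begin{proof}
Write
$$
\eta(b)=\int\langle\eta_0,\Lambda b\rangle+{\rm Re}\int\tr(dz\wedge\phi\wedge b^{0,2}),
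$$
where $\phi$ is a $(1,0)$-form along $\Sigma$. First take $k=0$ and $a^{0,1}=i\dbar_A\zeta$, with $\zeta$ zero on the boundary. Then $\nu(a)=0$, $(d_Aa)^{0,2}=0$ and $\Lambda d_Aa=\pm d_A^*d_A\zeta$. The Dirichlet Laplacian is surjective, so $\eta_0=0$.

Away from the slice over $z_0$, the form $\phi$ is smooth up to the boundary by (A1), and $dz\wedge\phi$ is holomorphic by (\ref{annih}). By Serre duality, over the set of stable slices $\phi$ is a holomorphic section of $u^*T^*R^*$, where $u=u_A$. Stokes' theorem, applied to (\ref{annih}) with $k=0$, shows that ${\rm Re}\,\phi$ annihilates $TL_i^*$ along $t=i$. So along $t=1$ we have ${\rm Re}\,\phi=\omega(v(s),\cdot)$ with $v(s)\in T_{\gamma(s)}L_1^*$. Applied with general $k$, it gives
\begin{equation}\label{divfree}
\int_\R dk\bigl(v(s)\bigr)\,ds=0 .
\end{equation}
By density this holds for every smooth $k$ with compact support in a small punctured neighborhood of a point of $\fc$.

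At least one of the limits is irreducible. We assume that it is $\alpha$; the argument at the other end is the same. The slices with $s\ll0$ are stable. Hence the non-stable interior slices lie over a discrete set, and the domain of $u$ is connected. The map $u$ is not constant: otherwise $\gamma^{-1}(\alpha)$ would be open and closed in $\R$, and $\beta=\alpha$.

Suppose $\phi\ne0$. We apply the asymptotic formula of \cite[Theorem B]{RS}. Its proof concerns a linear Cauchy-Riemann equation whose coefficients converge exponentially, so it applies to $\phi$ as well as to $\partial_su$. In holomorphic coordinates centered at $\alpha$ we get, as $s\to-\infty$,
\begin{equation}\label{asymp}
u=c\,e^{\lambda z}e_j+o(e^{\lambda s}),\qquad
\phi=ic'e^{\lambda' z}e_m^*+o(e^{\lambda's}).
\end{equation}
The same error bounds hold for the derivatives. Here $c,c'$ are nonzero real numbers and $\lambda,\lambda'>0$. The boundary conditions give $\lambda\in\vartheta_j+\pi\Z$ and $\lambda'\in-\vartheta_m+\pi\Z$. If $\lambda'/\lambda$ were a rational number $q>0$, then $q\vartheta_j+\vartheta_m\in\pi\mathbb Q$. Condition \ref{angles} excludes this, also when $j=m$. So $\lambda'/\lambda$ is irrational, and the next sublemma gives a contradiction.
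\end{proof}

\begin{sublem}
If $\lambda'/\lambda$ is irrational, then (\ref{divfree}) and (\ref{asymp}) cannot both hold.
\end{sublem}

\begin{proof}
Take coordinates $x^1,\dots,x^n$ on $L_1$ at $\alpha$ whose axes are tangent to the lines $\R e^{i\vartheta_l}e_l$. Choose the sign of $\sigma=x^j$ so that it is positive on $\gamma(s)$ for $s\ll0$. This part of $\gamma$ is then a graph $\Gamma_0(\sigma)$, $0<\sigma<\epsilon$.

A nonconstant holomorphic map with totally real boundary values vanishes to finite order at boundary points. Since also $\beta\ne\alpha$, the set $\gamma^{-1}(\alpha)$ is finite. Each of its points gives two half branches of $\gamma$ issuing from $\alpha$. A half branch whose initial direction is not that of $\Gamma_0$ is disjoint from $\Gamma_0$ near $\alpha$. The others are graphs $\Gamma_1(\sigma),\dots,\Gamma_r(\sigma)$. On each of them the parameter $s=s_b(\sigma)$ is a smooth function of a root of $\sigma$. For $b=0,\dots,r$ put
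$$
V_b(\sigma)=v(s_b(\sigma))\,|s_b'(\sigma)| .
$$
For $b\ge1$, the functions $\Gamma_b$, $V_b$ and their derivatives have asymptotic expansions in rational powers of $\sigma$. Put $\rho=\lambda'/\lambda-1$. By (\ref{asymp}), for some $c''\neq0$,
\begin{equation}\label{Vzero}
V_0=\sigma^{\rho}\bigl(c''\partial_{x^m}+o(1)\bigr),\qquad
V_0'=\sigma^{\rho-1}\bigl(\rho c''\partial_{x^m}+o(1)\bigr).
\end{equation}

Every interval contains a subinterval $I$ on which each $\Gamma_b$ is either identically equal to $\Gamma_0$ or nowhere equal to it. Choose a sequence of such intervals tending to $0$ for which the set $J$ of the indices $b\ge1$ of the first kind is always the same. Put $U=V_0+\sum_{b\in J}V_b$. For $k$ supported close to a point of $\Gamma_0(I)$, equation (\ref{divfree}) reads $\int_I dk(U)\,d\sigma=0$. Functions $k$ which vanish on the arc show that $U$ is tangent to it, so $U=U^j\,\Gamma_0'$. General $k$ then show that $U^j$ is constant on $I$.

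If $m=j$, we obtain on these intervals
$$
(V_0^j)'=-\sum_{b\in J}(V_b^j)' .
$$
If $m\ne j$, we obtain
$$
V_0^m-V_0^j(\Gamma_0^m)'=-\sum_{b\in J}\bigl(V_b^m-V_b^j(\Gamma_b^m)'\bigr).
$$
In both cases, by (\ref{Vzero}), the left side is asymptotic to a nonzero multiple of an irrational power of $\sigma$. The right side is either asymptotic to a nonzero multiple of a rational power, or smaller than every power. So the two sides cannot agree along a sequence tending to $0$.
\end{proof}

\subsection{Proof of Proposition \ref{trans}}

We work locally in the open set of $f$ for which $L_0^*$ and $L_1^*$ are transversal. There the points of $\fc$ depend smoothly on $f$. By Lemma \ref{coker} with $\nu=0$, the space of pairs $(A,f)$ with $A\in\cM_S(\alpha,\beta)$ is cut out transversally on an open subset. This subset contains every pair for which $f$ satisfies Condition \ref{angles}. The Sard-Smale theorem on this subset gives (2).

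For (3) we consider two incidence conditions. An interior slice is non-stable if and only if $E_z$ has a holomorphic line subbundle $F$ of degree $d\ge0$. Take $z$ and a smooth line subbundle $F$ of degree $d$ as new variables, and add the equation that $F$ is holomorphic in $E_z$. Its linearization in $F$ is $\dbar$ on ${\rm Hom}(F,E_z/F)$, which has real index $2(1-g-2d)$. A cokernel element of the combined problem, with $f$ variable, gives a pair $(\eta,\nu)$ satisfying (\ref{annih}). Here $\nu$ comes from a functional on $H^1({\rm Hom}(F,E_z/F))$, so it kills the complex gauge directions. By Lemma \ref{coker}, $\eta=0$, and then $\nu=0$. So for generic $f$ the triples $(A,z,F)$ form a manifold of dimension
$$
\ind D_A+2+2(1-g-2d)\le0 .
$$
Translation acts freely on it, so it is empty.

A boundary slice is non-stable if and only if it is reducible. The reducible strata of $\cL_i$ do not depend on $f$ and have codimension at least $2g-2$. We apply Lemma \ref{coker} with $\nu$ conormal to a stratum. For generic $f$, the pairs of a solution and a reducible boundary slice form manifolds of dimension at most $\ind D_A+1-(2g-2)<0$. This proves (3). \qed

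\section{Handlebody ends and the chain isomorphism}\label{sec:chain}

In this section we prove Proposition \ref{chain}. We may assume $\fc\neq\emptyset$.

\subsection{Construction of the isomorphism 1: Perturbed handlebodies}

Let $H$ be a handlebody of genus $g$ and $h$ a holonomy perturbation on it. Put $G(B)=*F_B+\nabla h(B)$, and let $\cC=G^{-1}(0)$. No boundary condition is imposed here. The restriction of $\cC$ to the boundary was studied by Herald \cite{He}.

\begin{lem}\label{submersion}
Let $h$ be small.
\begin{enumerate}
\item The quotient of $\cC$ by the based gauge group is a compact manifold, which is a small deformation of $SU(2)^g$. Moreover $T_B\cC=\ker dG_B$ at every $B\in\cC$, reducible or not.
\item If $\|G(B)\|_{L^2}$ is small, there is $B'\in\cC$ with $\|B-B'\|_{W^{1,2}}\le C\|G(B)\|_{L^2}$. Here the norm is defined using $B'$, and $C$ is independent of $B$.
\end{enumerate}
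\end{lem}

\begin{proof}
Consider the map $(B,\varphi)\mapsto G(B)+d_B\varphi$ from $W^{1,2}$ to $L^2$, where $\varphi$ is a $0$-form vanishing on $\partial H$. Since $d_B^*G(B)=0$, the two terms are orthogonal. So the zero set is $\cC\times\{0\}$. For $h=0$ the cokernel of the derivative at a zero is $H^1(H,\partial H;{\rm ad}B)=H^2(H;{\rm ad}B)^*$. This vanishes, because $H$ retracts to a graph. So the map is a submersion near the flat connections, and remains one for small $h$.

Suppose $\|G(B_l)\|_{L^2}\to0$, where $h$ is fixed or tends to $0$. By Uhlenbeck's theorem a subsequence converges weakly in $W^{1,2}$, modulo gauge, to a solution. The curvatures converge strongly in $L^2$. So the convergence is strong in Coulomb gauge relative to the limit. Both statements now follow from the implicit function theorem.
\end{proof}

\begin{lem}\label{realize}
For small $f$ there is a small holonomy perturbation $h$ on $H_1$ such that restriction to $\Sigma$ identifies $\cC/{\rm gauge}$ with $L_1^f$. It vanishes near the reducible flat connections.
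\end{lem}

\begin{proof}
Choose averaged traces $\Psi=(\Psi_1,\dots,\Psi_r)$ which are injective on $R(H_1)$ and immersive on its irreducible part. Let $Q'$ be a compact neighborhood of $Q$ in this part. By the proof of Lemma \ref{submersion}, the classes of pairs $(B,y)$ near $Q'\times\{0\}$ which solve
$$
*F_B+\textstyle\sum_l y_l\nabla\Psi_l(B)=0,\qquad y\in\R^r,
$$
form a manifold $Z$ of dimension $n+r$. Let $\pi:Z\to R^*$ be the restriction to $\Sigma$.

The differential of the $1$-form $b\mapsto\int_{H_1}\langle F_B\wedge b\rangle$ is the symplectic form of the boundary. On $Z$ this $1$-form equals $-y\cdot d\Psi$. Hence $\pi^*\omega=\pm\,dy\wedge d\Psi$. Since $\Psi$ is an immersion on $Q'$, it follows that $\pi$ is a submersion along $y=0$. Choose a section $\varsigma$ of $\pi$ over a Weinstein neighborhood of $Q'$, with $y=0$ on $Q'$.

The form $\varsigma^*(y\cdot d\Psi)$ is a primitive of $\pm\omega$ which vanishes along $Q'$. So it is $\pm$ the canonical $1$-form plus $d\chi$, where $\chi|_{Q'}=0$. On the graph of $df$ it is therefore the differential of $\pm f+\chi$. This function and $y$ both vanish on the part of the graph outside $Q$.

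The map $\Psi\circ\varsigma$ embeds the graph in $\R^r$. Hence there is a function $\bar h$ on $\R^r$ whose value along the image is $\pm f+\chi$ and whose differential there is $y$. We take it affine in the normal directions and then cut it off. We arrange that its support is disjoint from $\Psi(R(H_1)\setminus{\rm Int}\,Q')$. It tends to $0$ with $f$.

Put $h=\bar h\circ\Psi$. The connections in $\varsigma({\rm graph}\,df)$ and the flat connections outside $Q'$ solve $G=0$. Modulo the based gauge group they form a closed manifold of dimension $3g$. By Lemma \ref{submersion} (1) there are no other solutions.
\end{proof}

From now on we use this $h$ on $H_1$ and no perturbation on $H_0$. Let $\cC_0,\cC_1$ be the two solution spaces. The critical set of the perturbed Chern-Simons functional on $Y$ is $\fc^+$. By the Mayer-Vietoris sequence, the transversality of $L_0^*$ and $L_1^*$ makes it nondegenerate. On $H_i$ with the boundary condition $\cL_i$, the critical set is the whole of $\cC_i$.

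\begin{lem}\label{decay}
There are $\epsilon,\delta_0>0$ with the following property. A solution of (\ref{asd}) on $[0,T]\times H_i$ with energy less than $\epsilon$ satisfies, in temporal gauge,
$$
\|\partial_sB(s)\|_{L^2}\le C\bigl(e^{-\delta_0s}+e^{-\delta_0(T-s)}\bigr),\qquad 1\le s\le T-1 .
$$
The same estimate holds in higher norms. For $T=\infty$ the solution converges exponentially to a point of $\cC_i$. The constants are uniform, also near the reducible points of $\cC_i$.
\end{lem}

\begin{proof}
By (A1) and (A2), $\|\partial_sB\|_{L^2}=\|G(B)\|_{L^2}$ is small for each $s$ in the stated range. The circle valued functional is constant on $\cC_i$, since $\cC_i/{\rm gauge}$ is connected. Let $c(B)$ be its real lift near $\cC_i$ which vanishes on $\cC_i$.

Take $B'$ as in Lemma \ref{submersion} (2). Then $c(B)$ is a sum of two terms. One is the integral of $G$ along the segment from $B'$ to $B$. The other is the symplectic area between the restriction of this segment to $\Sigma$ and a short path in $\cL_i$. The trace map $W^{1,2}(H_i)\to L^4(\Sigma)$ is bounded, and $\cL_i$ is an $L^4$ submanifold which is compact modulo gauge. So both terms are $O(\|B-B'\|^2_{W^{1,2}})$. Hence along the solution
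$$
|c(B(s))|\le C\|G(B(s))\|_{L^2}^2=-C\,\tfrac{d}{ds}c(B(s)).
$$
This gives the exponential estimate for the energy on unit intervals. The form $\partial_sB$ solves the linearized equation, so (A1) gives the other estimates.
\end{proof}

\subsection{Construction of the isomorphism 2: The $4$-manifold and the index}

Let $S'$ be a disk with four boundary punctures, and let $a_0,l_0,l_1,a_1$ be its boundary arcs in cyclic order. Give it a metric which is a product near the boundary and a flat strip near each puncture. Put
$$
X=(a_0\times H_0)\cup(S'\times\Sigma)\cup(a_1\times H_1).
$$
We impose the condition $\cL_i$ on the boundary component $l_i\times\Sigma$, and apply $h$ along $a_1\times H_1$. The manifold $X$ has the following ends.
\begin{enumerate}
\item $(-\infty,0]\times Y$, between $a_1$ and $a_0$. Here solutions have a limit $\alpha\in\fc^+$.
\item $[0,\infty)\times[0,1]\times\Sigma$, between $l_0$ and $l_1$. Here they have a limit $\beta\in\fc^+$.
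\item $[0,\infty)\times H_i$, with a collar added, between $a_i$ and $l_i$. Here they have a limit $B_i\in\cC_i$.
\end{enumerate}
We will fix $\alpha,\beta$ and let the $B_i$ vary. Let $\cB_X(\alpha,\beta)$ be the space of gauge equivalence classes of exponentially convergent connections which satisfy the boundary conditions and have both $B_i$ irreducible. Let $\cB_Y(\alpha,\beta)$ be the usual configuration space on $\R\times Y$.

On each of $X$, $\R\times Y$ and $S\times\Sigma$ we put $\widetilde F=F_A+*_3\nabla h$ and
$$
\kappa(A)=-\frac1{8\pi^2}\int\langle\widetilde F\wedge\widetilde F\rangle .
$$
This is invariant under deformations of $A$, because the $\cL_i$ are Lagrangian and the limits are critical points. For a solution of (\ref{asd}) it equals $\|\widetilde F\|^2_{L^2}/8\pi^2$.

For $B\in\cC_i$, Lemma \ref{submersion} shows that $\ker\mathcal H$ is the sum of the Lie algebra of the stabilizer and $T_B\cC_i/{\rm im}\,d_B$. We denote their dimensions by $h^0(B)$ and $h^1(B)$. Then $h^1-h^0=3g-3$. For a connection $A$ on $X$, with $B_i$ reducible or not, we define
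\begin{equation}\label{index}
\ind A=\ind D_{A,\delta}+h^1(B_0)+h^1(B_1).
\end{equation}
Here $D_{A,\delta}$ acts on sections which decay at a sufficiently small rate $\delta>0$. On $\R\times Y$ and $S\times\Sigma$ we put $\ind A=\ind D_{A,\delta}$.

\begin{lem}\label{strata}
The number $\ind A$ is invariant under deformations of $A$, including those which move $B_i$ from one stratum to another. It is the expected dimension of the moduli space if both $B_i$ are irreducible. If some $B_i$ is confined to a reducible stratum, the expected dimension is at most $\ind A-4$.
\end{lem}

\begin{proof}
Move $B_i$ from a reducible point $B$ to a nearby irreducible point, keeping $\delta$ fixed. The Fredholm index does not change. Of the $h^0(B)+h^1(B)$ zero eigenvalues, $3g-3$ remain zero. The other $2h^0(B)$ belong to the block $\left(\begin{smallmatrix}0&d\\ d^*&0\end{smallmatrix}\right)$ of $\mathcal H$, whose spectrum is symmetric. Decreasing $\delta$ past the positive ones raises the Fredholm index by $h^0(B)$. This compensates the drop of $h^1$.

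If $B_i$ ranges over a stratum $Z_i$ of $\cC_i/{\rm gauge}$, the expected dimension is $\ind D_{A,\delta}+\dim Z_0+\dim Z_1$. On the three strata, $h^1-\dim Z_i$ equals $0$, $2g-2$ and $3g$.
\end{proof}

Each $\alpha\in\fc^+$ defines a \emph{constant solution} $c_\alpha$ on $X$. It is the pullback of $\alpha|_{H_i}$ to $a_i\times H_i$ and of $\alpha|_\Sigma$ to $S'\times\Sigma$. These are the only solutions with $\kappa=0$.

\begin{lem}\label{constant}
For $\alpha\in\fc$ the solution $c_\alpha$ is regular and $\ind c_\alpha=0$. Also $\ind c_\theta=-3$.
\end{lem}

\begin{proof}
On $H_i$ and on $Y$ we have the deformation complex of $\alpha$, with differentials $d_\alpha$, $*dG_\alpha$, $d_\alpha$. Its tensor product with the de Rham complex of $a_i$, together with the twisted de Rham complex of $S'\times\Sigma$, gives a complex $(\Omega^*(X),\mathfrak d)$. The Hessian of $h$ is symmetric, so Stokes' formula holds for $\mathfrak d$. By the Poincar\'e lemma in the $S'$ and $a_i$ directions, its cohomology is that of the complex on $Y$. Hence $H^1=H^2=0$.

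The linearized equation is $(\mathfrak da)^+=0$. Here $a$ satisfies the boundary conditions, decays on the ends (1) and (2), and converges to a harmonic element of $T\cC_i$ on the ends (3). For such $a$, let $a_\Sigma$ be its restriction to the boundary slices. Then
$$
-\|\mathfrak da\|^2_{L^2}=\int_X\langle\mathfrak da\wedge\mathfrak da\rangle
=\sum_i\pm\int_{l_i}ds\int_\Sigma\langle a_\Sigma\wedge\partial_sa_\Sigma\rangle=0 .
$$
So $a$ is closed, and hence is an infinitesimal gauge transformation.

Let $\eta$ be a self-dual form in the cokernel. Then $\mathfrak d\eta=0$, and the restriction of $\eta$ to $l_i\times\Sigma$ is $ds\wedge b$ with $b(s)\in T\cL_i$. On the ends (3) it converges to a harmonic form. This limit is zero, because the limit of $a$ is arbitrary. So $\eta$ decays exponentially on all ends. Since $H^2=0$, we can write $\eta=\mathfrak dw$, where $w$ converges on each end to a closed form independent of $s$. Along $l_i$ we have $\partial_sw_\Sigma\equiv b$ modulo exact forms, and the limit of $w_\Sigma$ at the end (3) lies in $T\cL_i$. Thus $w_\Sigma\in T\cL_i$ everywhere on $l_i$, and
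$$
\|\eta\|^2_{L^2}=\int_X\langle\mathfrak dw\wedge\eta\rangle=\sum_i\pm\int_{l_i}ds\int_\Sigma\langle w_\Sigma\wedge b\rangle=0 .
$$

The number (\ref{index}) is the dimension of the kernel modulo gauge, minus the dimensions of the cokernel and of the stabilizer of $c_\alpha$. The lemma follows.
\end{proof}

\subsection{Construction of the isomorphism 3: Gradings and orientations}

We write $\#$ for concatenation along a common limit.

\begin{lem}\label{topology}
For $\alpha,\beta\in\fc$, the map $\cB_Y(\alpha,\beta)\to\cB_X(\alpha,\beta)$, $A\mapsto A\#c_\beta$, is bijective on $\pi_0$ and surjective on $\pi_1$.
\end{lem}

\begin{proof}
Take a point or a loop in $\cB_X(\alpha,\beta)$. Restriction to $l_i\times\Sigma$ gives a path in $L_i$ from $[B_i]$ to $\beta$, or a loop of such paths. The reducibles have codimension at least $4$ in $\cL_i$, so after a small deformation these paths lie in $L_i^*$. We contract each path along itself to $\beta$. The limit $B_i$ follows this motion by Lemma \ref{realize}, and cutoff functions extend the homotopy over $X$.

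After a linear homotopy of the component along $l_i$, each connection is gauge equivalent to $c_\beta$ on the union of $\partial X$ and the cross sections at infinity of the ends (2) and (3). Now $X$, completed by its cross sections at infinity, is a copy of $[0,1]\times Y$. The union just described is $\{1\}\times Y$, and $c_\beta$ restricts to $\beta$ on it. So our family has become a family of connections on $[0,1]\times Y$ from $\alpha$ to $\beta$. This proves surjectivity on $\pi_0$ and $\pi_1$. The components of $\cB_Y(\alpha,\beta)$ are distinguished by $\kappa$, which proves injectivity.
\end{proof}

On $\R\times Y$ the index is congruent to $\mu(\alpha)-\mu(\beta)$ modulo $8$, and two connections with the same limits satisfy
\begin{equation}\label{monotone}
\kappa(A)-\kappa(A')\in\Z,\qquad \ind A-\ind A'=8\bigl(\kappa(A)-\kappa(A')\bigr).
\end{equation}
See \cite{Fl,D2}. By Lemmas \ref{strata}, \ref{constant} and \ref{topology}, the same holds on $X$, for arbitrary $B_i$. By considering $c_\alpha\#A$ we see that it also holds on $S\times\Sigma$. If a limit is $\theta$, we attach a fixed connection joining $\theta$ to a point of $\fc$. So (\ref{monotone}) holds in that case too.

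Fix Floer's coherent orientations $o$ over the spaces $\cB_Y(\alpha,\beta)$. The linearization at $c_\beta$ is invertible, so its determinant line is canonically trivial. By Lemma \ref{topology} there is a unique orientation over $\cB_X(\alpha,\beta)$ with $o(A\#c_\beta)=o(A)$. For $U\in\cB_S(\beta,\beta')$ we define $o(U)=o(c_\beta\#U)$.

We check that these orientations are compatible with gluing. On the end (1) this holds by definition. On the end (2), let $A_X\in\cB_X(\alpha,\beta)$. Deform $A_X$ to $A\#c_\beta$, and $c_\beta\#U$ to $A'\#c_{\beta'}$. Then $A_X\#U$ is deformed to $A\#A'\#c_{\beta'}$, so
$$
o(A_X\#U)=o(A)\,o(A')=o(A_X)\,o(U).
$$
Taking $A_X=c_\alpha\#U'$ gives $o(U'\#U)=o(U')\,o(U)$. This proves Proposition \ref{chain} (1).

\subsection{Construction of the isomorphism 4: Proof of Proposition \ref{chain}}

On $Y$ we add to $h$ a small perturbation $h'$, which vanishes near $\fc^+$ and makes the trajectories with an irreducible limit regular \cite[Section 5.5]{D2}. This defines $(C_*(Y,P),\partial_Y)$. On the end (1) of $X$ we use $h+h_s$. Here $h_s$ is a small path of holonomy perturbations, equal to $h'$ for $s\le-2$ and to $0$ for $s\ge-1$. For a solution, the energy then differs from $\kappa$ by an error which tends to $0$ with $h_s$.

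\begin{lem}\label{regularX}
For generic $h_s$, every solution on $X$ with $(\alpha,\beta)\ne(\theta,\theta)$ is regular in the moduli space where the $B_i$ vary in their strata.
\end{lem}

\begin{proof}
We first show that $A$ is irreducible on $\{s\}\times Y$ for $s\le0$. A gauge transformation which fixes one of these restrictions fixes all of them, by unique continuation for the gradient flow \cite[Section 8]{SW}. If it is noncentral, then $\alpha=\theta$, and the slices over an open subset of $S'$ are non-stable. Where $h_s=0$ the slices form a holomorphic family, so all of them are non-stable. Hence also $\beta=\theta$, which is excluded.

Let $\eta$ be a cokernel element which is orthogonal to all variations of $h_s$. On the end (1) it is a path of $1$-forms on $Y$, each orthogonal to the gauge orbit. Holonomy functions separate tangent vectors at an irreducible connection, so $\eta=0$ for $-2<s<-1$. By unique continuation along the flow, $\eta=0$ on the whole end. By local unique continuation, $\eta=0$ on $S'\times\Sigma$. By unique continuation along $a_i$, it vanishes on $a_i\times H_i$. The Sard-Smale theorem now applies.
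\end{proof}

Every nonconstant solution on $\R\times Y$ or $S\times\Sigma$ has index at least $1$. If its limits are distinct, this follows from regularity. If they are equal, (\ref{monotone}) gives at least $8$ for an irreducible limit and at least $5$ for $\theta$.

Let $\cM_X^d(\alpha,\beta)$ be the space of solutions of index $d$ in $\cB_X(\alpha,\beta)$.

\begin{lem}\label{compact}
Let $\alpha,\beta\in\fc$. Then $\cM_X^0(\alpha,\beta)$ and $\cM_S^1(\alpha,\beta)/\R$ are finite. The space $\cM_X^1(\alpha,\beta)$ is the interior of a compact $1$-manifold with boundary
$$
\bigcup_{\alpha'\in\fc}\bigl(\cM_Y^1(\alpha,\alpha')/\R\bigr)\times\cM_X^0(\alpha',\beta)\ \ \sqcup\ \
\bigcup_{\beta'\in\fc}\cM_X^0(\alpha,\beta')\times\bigl(\cM_S^1(\beta',\beta)/\R\bigr).
$$
\end{lem}

\begin{proof}
Take a sequence in $\cM_X^d(\alpha,\beta)$ with $d\le1$. Its energy is bounded by (\ref{monotone}). By (A2), (A4) and Lemma \ref{decay}, a subsequence has a weak limit which consists of:
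\begin{enumerate}
\item a chain of nonconstant trajectories on $\R\times Y$ from $\alpha$ to some $\alpha'\in\fc^+$;
\item a solution $A_\infty$ on $X$ with limits $\alpha'$, $\beta'$ and some $B_i\in\cC_i$;
\item a chain of nonconstant trajectories on $S\times\Sigma$ from $\beta'\in\fc^+$ to $\beta$.
\end{enumerate}
Let $e\ge0$ be the energy lost by bubbling or along the handlebody ends. Let $T_1,\dots,T_r$ be the trajectories in the two chains, and let $b$ be the number of breaks at $\theta$. By (\ref{monotone}) and (A4), $e$ is an integer and
\begin{equation}\label{count}
d=\ind A_\infty+\sum_{j=1}^r\ind T_j+3b+8e .
\end{equation}

Suppose $\alpha'=\beta'=\theta$. Then $\kappa(A_\infty)$ is an integer, and it is nonnegative because $h_s$ is small. Hence $\ind A_\infty\ge-3$ by Lemma \ref{constant}. Since $r\ge2$ and $b\ge2$, we get $d\ge5$, which is impossible.

So $A_\infty$ is regular by Lemma \ref{regularX}. By Lemma \ref{strata} we have $\ind A_\infty\ge0$, and $\ind A_\infty\ge4$ if some $B_i$ is reducible. Now (\ref{count}) shows that both $B_i$ are irreducible, $b=e=0$, and $r\le d$. As no energy is lost, Lemma \ref{decay} gives uniform exponential decay on the handlebody ends. So the subsequence converges there in the weighted norms. If $r=0$ it converges in $\cM_X^d(\alpha,\beta)$. If $r=1$ it converges to one of the listed pairs. By (A4), each such pair is the limit of exactly one end of $\cM_X^1(\alpha,\beta)$.

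For $\cM_S^1(\alpha,\beta)/\R$ we have (\ref{count}) with $d=1$ and without the term $\ind A_\infty$. This forces $r=1$ and $b=e=0$. So this discrete space is compact.
\end{proof}

This proves Proposition \ref{chain} (2). We define
$$
N\alpha=\sum_{\beta\in\fc}\#\cM_X^0(\alpha,\beta)\,\beta .
$$
This map has degree $0$. The orientations are compatible with gluing, and translation of a trajectory lengthens the neck on one of the ends (1), (2) and shortens it on the other. So Lemma \ref{compact} gives $N\partial_Y-\partial_SN=0$.

We finally show that $N$ is invertible over $\Z$. For $\alpha,\beta$ of the same degree, let $\kappa(\alpha,\beta)$ be the value of $\kappa$ on the component of $\cB_X(\alpha,\beta)$ of index $0$. By Lemma \ref{topology} it is the corresponding value on $\R\times Y$. So it has the form $CS(\alpha)-CS(\beta)$, for suitable real lifts of the perturbed Chern-Simons functional.

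Suppose $\kappa(\alpha,\beta)\le0$. Let the paths $h_s$ tend to zero, and take a sequence of solutions in the corresponding spaces $\cM_X^0(\alpha,\beta)$. Their energies tend to $\kappa(\alpha,\beta)$, which must therefore be $0$. So there is no bubbling or breaking, and they converge to a constant solution. Hence $\alpha=\beta$. By Lemma \ref{constant} and the implicit function theorem, for small $h_s$ there is exactly one solution near $c_\alpha$, and its sign is $+1$. Thus for sufficiently small $h_s$,
$$
N\alpha=\alpha+\sum_{CS(\beta)<CS(\alpha)}n_{\alpha\beta}\,\beta,\qquad n_{\alpha\beta}\in\Z .
$$
So $N$ is an isomorphism. This completes the proof of Proposition \ref{chain}, and with it the proof of Theorem \ref{main}. \qed

\end{document}
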